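\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=32mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cE{\mathcal{E}}
\newcommand\rH{\mathrm{H}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\End{\mathrm{End}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\spec{\mathrm{sp}}

\begin{document}
\title{The kernel of specialisation on \'etale fundamental groups}
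\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective complex variety with good reduction at a prime $p$. Grothendieck's specialisation map, from the \'etale fundamental group of $X$ to that of its reduction, is surjective and is an isomorphism on prime-to-$p$ quotients. We show that it is never injective if $\pi_1(X(\C))$ has a complex representation with infinite image: the kernel then has infinite image in some $p$-adic representation. The proof combines Frobenius weights at an auxiliary prime with non-abelian Hodge theory. We also treat varieties over $\bar{\F}_p$ which need not lift. The profinite completion of a higher rank $S$-arithmetic group can be the fundamental group of such a variety only if the group is of Hodge type and the finite places in $S$ form a non-empty set of places above $p$.
\end{abstract}

\tableofcontents

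\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $A$ be a complete discrete valuation ring of characteristic $0$, with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p$. Take a smooth projective $A$-scheme $\cX$ with geometrically connected fibres. Identify $\bar K$ with $\C$, and write $X:=\cX_{\C}$ and $\Gamma:=\pi_1(X(\C))$. By \cite[X]{SGA1} there is a surjection
$$
\spec\colon \hat\Gamma=\pi_1(\cX_{\bar K})\longrightarrow \pi_1(\cX_k),
$$
inducing an isomorphism on maximal prime-to-$p$ quotients.

This leaves open whether $\spec$ can be an isomorphism when the groups are infinite. There is one classical obstruction. The $p$-adic Tate module of an abelian variety of dimension $g$ has rank $2g$ in characteristic $0$, and at most $g$ in characteristic $p$. So $\spec$ has a kernel whenever some finite cover of $X$ has non-zero first Betti number. This argument is silent on groups with property (T), for instance.

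We settle the question for all groups with an infinite complex linear quotient. Theorem \ref{main} says that \emph{$\ker(\spec)$ has finite image in every continuous $p$-adic representation of $\hat\Gamma$ if and only if every complex representation of $\Gamma$ has finite image}. There is no restriction on $p$, on the ramification of $A$, or on the type of the reduction.

In Section \ref{comp}, we use companions and Frobenius weights at a second prime to show that vanishing of $\rH^1$ for semisimple $p$-adic representations of $\Gamma$ forces all representations to be rigid and integral.

Section \ref{kernel} contains the main argument. Suppose that $\ker(\spec)$ is finite in every $p$-adic representation. Classes in $\rH^1$ coming from the special fibre are isotropic for the Lefschetz pairing, so $\rH^1$ vanishes and Section \ref{comp} applies. Next, each $p$-adic local system on the special fibre gives a flat bundle on $X$ whose underlying bundle is semistable. By counting, every flat bundle with adjoint monodromy arises in this way. Rigid flat bundles underlie variations of Hodge structure, so semistability makes them unitary, and integrality then makes their monodromy finite.

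In Section \ref{nolift}, we drop the lifting and ask when the fundamental group of a smooth projective variety over $\bar\F_p$ can be the profinite completion of a representation-rigid discrete group. We compare the action of $\Gal(\bar\Q/\Q)$ on traces of group elements with its action on traces of Frobenius. This gives a characteristic $p$ form of Simpson's theorem that rigid lattices in K\"ahler geometry are of Hodge type \cite[\S4]{Sim}, together with a restriction at $p$ which has no complex counterpart. In particular, the profinite completions of $\SL_n(\Z)$ for $n\ge3$ and of $\Sp_{2g}(\Z)$ for $g\ge 2$ never occur.

The closest earlier work known to us is as follows. For curves in equal characteristic, non-injectivity of specialisation is a theorem of Tamagawa \cite{Tam}. Esnault, Srinivas and Stix \cite{ESS} obstruct liftings by showing that some fundamental groups have no discrete model. Restrictions on Malcev completions in characteristic $p$ are given in \cite{Pri} and \cite{HW}; those completions are trivial for the groups of interest here. The method of counting rigid objects is due to Esnault and Groechenig \cite{EG1,EG2}, and \cite{EG2} deduces unitarity of rigid connections from vanishing $p$-curvature. Lemma \ref{arithpt} is an argument of Drinfeld \cite{Dri1} and of de Jong and Esnault \cite{dJE}, which we include in the form we need. Frobenius trace fields of rigid local systems are studied in \cite{KL}.

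\section{Representations and their companions}\label{comp}

All representations are finite-dimensional. The \emph{monodromy group} of a representation is the Zariski closure of its image, and we write $h^i$ for $\dim\rH^i$.

An \emph{$l$-adic representation} of a profinite group is a continuous representation over $\bar\Q_l$. After conjugation, it takes values in $\GL_n(\cO_E)$ for a finite extension $E$ of $\Q_l$. An $l$-adic representation $V$ of a finitely generated group $\Gamma$ means one of $\hat\Gamma$. Every cocycle $\Gamma\to V$ is then bounded, so $\rH^1(\Gamma,V)$ agrees with the continuous cohomology group $\rH^1(\hat\Gamma,V)$.

\subsection{Frobenius weights}\label{weights}

Let $Y_0$ be a smooth, projective, geometrically connected variety over $\F_q$ with a rational point, and put $Y:=Y_0\otimes\bar\F_q$. The point gives a splitting $\pi_1(Y_0)=\pi_1(Y)\rtimes\hat\Z$. Write $\phi$ for the Frobenius automorphism of $\pi_1(Y)$.

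The following is the usual way of making a rigid representation arithmetic; compare \cite[Theorem 4]{Sim} and \cite[\S2.3]{Pri}.

\begin{lemma}\label{extend}
Let $l$ be any prime, possibly dividing $q$. Let $\rho$ be an irreducible $l$-adic representation of $\pi_1(Y)$ with determinant of finite order, such that $\rho\circ\phi\cong\rho$. Then $\rho$ extends to an $l$-adic representation of $\pi_1(Y_0)$ with determinant of finite order. The extension is unique up to twisting by a finite order character of $\hat\Z$.
\end{lemma}
\begin{proof}
Choose $g$ with $\rho\circ\phi=g\rho g^{-1}$ and $\det g=1$, and a finite extension $E$ of $\Q_l$ over which $\rho$ and $g$ are defined. The $\cO_E$-span of the image of $\rho$ is a lattice in $M_n(E)$, preserved under conjugation by $g$. So $g$ generates a bounded subgroup of $\SL_n(E)$, and $m\mapsto g^m$ extends continuously to $\hat\Z$. This gives the extension. Uniqueness follows from Schur's Lemma.
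\end{proof}

\begin{theorem}[{\cite[VII.6--7]{Laf}, \cite{Del2}, \cite{Dri2}}]\label{companions}
Let $l\nmid q$, and let $V$ be an irreducible $l$-adic representation of $\pi_1(Y_0)$ with determinant of finite order. For a closed point $y$, let $P_y$ be the characteristic polynomial of Frobenius at $y$.
\begin{enumerate}
\item The coefficients of all the $P_y$ generate a number field $E$.
\item The roots of $P_y$ have absolute value $1$ at every place not dividing $q$, finite or infinite.
\item For every prime $l'\nmid q$ and every embedding $\iota\colon E\to\bar\Q_{l'}$, there is a semisimple $l'$-adic representation $V'$ of $\pi_1(Y_0)$ with characteristic polynomials $\iota P_y$.
\end{enumerate}
\end{theorem}

We call $V'$ a \emph{companion} of $V$. By Chebotarev's theorem it is unique, and its determinant has finite order.

\begin{lemma}\label{betti}
In this situation, $h^i(Y,V)=h^i(Y,V')$ and $h^i(Y,\End V)=h^i(Y,\End V')$ for all $i$. If $V$ is irreducible on $\pi_1(Y)$, then so is $V'$.
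\end{lemma}
\begin{proof}
These sheaves are pure of weight $0$, so their $i$th cohomology groups are pure of weight $i$, by \cite[3.3.6]{Del1}. By the trace formula, $h^i$ is then the number of reciprocal zeros or poles of weight $i$ of the $L$-function. The $L$-functions of $V$ and $V'$ correspond under $\iota$, as do those of $\End V$ and $\End V'$. Finally, $V'$ is semisimple on $\pi_1(Y)$ by \cite[3.4.1]{Del1}, so it is irreducible there if $h^0(Y,\End V')=1$.
\end{proof}

\subsection{Testing rigidity at one prime}

In this subsection, $X$ is any smooth connected projective complex variety, and $\Gamma:=\pi_1(X(\C))$.

By a \emph{reduction} of $X$, we mean a fibre $Y_0/\F_q$ of a smooth projective model of $X$, with a section, over a finitely generated subring of $\C$. We allow $\F_q$ to be enlarged. The specialisation map $\hat\Gamma\to\pi_1(Y)$ is surjective, and is an isomorphism on prime-to-$q$ quotients. By smooth and proper base change, $\rH^1(Y,V)\cong\rH^1(\Gamma,V)$ for every $l$-adic representation $V$ of $\pi_1(Y)$ with $l\nmid q$.

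Let $M_n$ be the moduli scheme over $\Z$ of absolutely irreducible $n$-dimensional representations of $\Gamma$. It is of finite type, and its tangent space over a field at $\rho$ is $\rH^1(\Gamma,\End\rho)$. Its completed local ring at a closed point is the universal deformation ring of the corresponding representation, and is topologically generated by traces over the Witt vectors of the residue field.

We need de Jong's conjecture \cite{dJ}, proved by Gaitsgory.

\begin{theorem}[\cite{Gai}]\label{dejong}
Let $\F$ be a finite field of odd characteristic $l\nmid q$. Every continuous representation $\pi_1(Y_0)\to\GL_n(\F((t)))$ has finite image on $\pi_1(Y)$.
\end{theorem}

This is stated in \cite{Gai} for curves. The general case follows by restricting to a smooth complete intersection curve, after enlarging $\F_q$.

\begin{lemma}\label{arithpt}
Let $p$ be a prime, and $Z$ an irreducible component of $M_{n,\Q}$. There are a prime $l$, a reduction $Y_0/\F_q$ of $X$ with $q$ prime to $lp$, and an irreducible $l$-adic representation $\rho$ of $\pi_1(Y)$, such that $\rho\circ\phi\cong\rho$ and $\rho|_\Gamma\in Z(\bar\Q_l)$.
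\end{lemma}
\begin{proof}
Let $d=\dim Z$. By generic smoothness, $(M_n)_{\mathrm{red}}$ has a non-empty open subscheme $U$ which is smooth of relative dimension $d$ over $\Z$, with $U_\Q\subset Z$. Choose a closed point of $U$ whose residue field $\F$ has odd characteristic $l$. It gives an absolutely irreducible representation $\bar\rho\colon\Gamma\to\GL_n(\F)$, whose deformation ring $R$ satisfies
$$
R_{\mathrm{red}}\cong W(\F)[[t_1,\ldots,t_d]].
$$

Choose a reduction of $X$ with $q$ prime to $lp\,|\GL_n(\F)|$. The image of any deformation of $\bar\rho$ has order prime to $q$. Hence $R$ is also the deformation ring of $\bar\rho$ as a representation of $\pi_1(Y)$. That group has only finitely many homomorphisms to $\GL_n(\F)$, so after enlarging $q$ we may assume that $\phi$ fixes $\bar\rho$. Then $\phi$ acts on $R$ and on $R_{\mathrm{red}}$. Put
$$
B:=R_{\mathrm{red}}/(\phi(t_1)-t_1,\ldots,\phi(t_d)-t_d),
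$$
so that points of $B$ give deformations $\rho$ with $\rho\circ\phi\cong\rho$.

We claim that $B/lB$ is Artinian. If not, there is a local homomorphism $B\to\F'[[t]]$, with $\F'$ finite, whose image is not contained in $\F'$. It gives a representation $\rho\colon\pi_1(Y)\to\GL_n(\F'[[t]])$ with $\rho\circ\phi=g\rho g^{-1}$ for some $g\in\GL_n(\F'[[t]])$. As this group is profinite, $\rho$ extends continuously to $\pi_1(Y_0)$. By Theorem \ref{dejong}, $\rho$ has finite image, so its traces lie in $\F'$. This is a contradiction, since traces generate $R$.

Thus $B$ is finite over $\Z_l$. But $\dim B\ge(d+1)-d=1$, so there is a homomorphism $B\to\bar\Z_l$. It gives the required representation.
\end{proof}

\begin{proposition}\label{oneprime}
Fix a prime $p$, and suppose that $\rH^1(\Gamma,V)=0$ for every semisimple $p$-adic representation $V$ of $\Gamma$. Then:
\begin{enumerate}
\item every complex representation $V$ of $\Gamma$ is semisimple, with $\rH^1(\Gamma,V)=0$;
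\item there are finitely many isomorphism classes of complex representations in each dimension;
\item each of them can be defined over the ring of integers of a number field.
\end{enumerate}
\end{proposition}
\begin{proof}
Taking $V$ trivial shows that $\Gamma^{\mathrm{ab}}$ is finite, so all determinants have finite order.

Let $Z$ be a component of $M_{n,\Q}$, and take $\rho$ as in Lemma \ref{arithpt}. By Lemma \ref{extend}, it extends to $\pi_1(Y_0)$ with determinant of finite order. Since $p\nmid q$, it has a $p$-adic companion $\rho'$, which is irreducible on $\Gamma$ by Lemma \ref{betti}. The representation $\End\rho'$ is semisimple, as we are in characteristic $0$. Lemma \ref{betti} and the hypothesis now give
$$
h^1(\Gamma,\rho)=h^1(\Gamma,\rho')=0,\qquad h^1(\Gamma,\End\rho)=h^1(\Gamma,\End\rho')=0.
$$
The second equation shows that $Z$ is a single closed point. Its geometric points are then conjugate, so the first equation holds at all of them.

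Hence there are finitely many irreducible complex representations in each dimension, and all have vanishing $\rH^1$. By induction on length, $\rH^1$ vanishes for every representation. Since $\mathrm{Ext}^1_\Gamma(V,W)=\rH^1(\Gamma,V^\vee\otimes W)$, all representations are semisimple. This proves (1) and (2).

For (3), we use \cite[Theorem 1.1]{EG1}: an irreducible complex local system $V$ on a smooth projective variety, with determinant of finite order and $\rH^1(X,\End V)=0$, is defined over a ring of algebraic integers.
\end{proof}

\section{The kernel of specialisation}\label{kernel}

We return to the scheme $\cX/A$ of the introduction, with fibres of dimension $d\ge1$, and fix a relatively very ample line bundle $L$. Write
$$
\pi:=\pi_1(\cX_k)=\pi_1(\cX),\qquad N:=\ker(\spec\colon\hat\Gamma\to\pi).
$$

The identification of $\bar K$ with $\C$ costs no generality. Indeed, $A$ is finite over $W(k)$, so $\cX$ descends to a ring of the same kind with countable residue field. This changes neither \'etale fundamental group, and makes $\bar K$ isomorphic to $\C$. We thus have inclusions $\bar\Q\subset\bar\Q_p\subset\bar K=\C$.

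\subsection{Cup products}

The next lemma generalises the bound on the $p$-rank of an abelian variety.

\begin{lemma}\label{half}
If $V$ is a semisimple $p$-adic representation of $\pi$, then
$$
h^1(\pi,V)+h^1(\pi,V^\vee)\le h^1(\Gamma,V)=h^1(\Gamma,V^\vee).
$$
\end{lemma}
\begin{proof}
By Bertini's theorem over $k$, we may cut $\cX$ by $d-1$ hyperplanes to obtain a smooth relative curve $\mathcal C$ with geometrically connected fibres. Let $C:=\mathcal C(\C)$. The Hard Lefschetz Theorem holds for semisimple complex local systems, by \cite[\S2]{Sim}. Together with Poincar\'e duality, it shows that the pairing
$$
\rH^1(\Gamma,V)\times\rH^1(\Gamma,V^\vee)\to\bar\Q_p,\qquad
(a,b)\mapsto\int_X a\cup b\cup c_1(L)^{d-1}=\int_C a\cup b
$$
is perfect. As $\spec$ is surjective, $\rH^1(\pi,V)$ and $\rH^1(\pi,V^\vee)$ are subspaces of the two factors. It suffices to show that they are orthogonal.

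After scaling, classes $a,b$ in these subspaces are given by cocycles of $\pi$ with values in an $\cO_E$-lattice and its dual, for some finite extension $E$ of $\Q_p$. The map $\pi_1(C)\to\pi$ factors through $\pi_1(\mathcal C_k)$. So the reduction of $(a\cup b)|_C$ modulo $p^m$ comes from
$$
\rH^2(\pi_1(\mathcal C_k),\cO_E/p^m)\subset\rH^2_{\text{\'et}}(\mathcal C_k,\cO_E/p^m).
$$
The group on the right vanishes by the Artin--Schreier sequence, because $\mathcal C_k$ is a proper curve over an algebraically closed field of characteristic $p$. Thus $(a\cup b)|_C\in\rH^2(C,\cO_E)=\cO_E$ is divisible by every power of $p$, and is zero.
\end{proof}

\begin{proposition}\label{vanish}
Suppose that $N$ has finite image in every $p$-adic representation of $\Gamma$. Then $\rH^1(\Gamma,V)=0$ for every semisimple $p$-adic representation $V$.
\end{proposition}
\begin{proof}
A continuous cocycle $c\colon\hat\Gamma\to V$ defines a $p$-adic representation extending $\bar\Q_p$ by $V$. The image of $N$ in it is finite, so after changing $c$ by a coboundary we may assume that $c|_N=0$. Then $c$ factors through $\pi$ and takes values in $V^N$. Hence
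$$
\rH^1(\Gamma,V)=\rH^1(\pi,V^N).
$$
Apply this also to the semisimple representation $W:=V^N$ and to its dual. With $h:=h^1(\Gamma,W)=h^1(\Gamma,V)$, Lemma \ref{half} then reads $2h\le h$.
\end{proof}

\subsection{Flat bundles from the special fibre}

We identify complex representations of $\Gamma$ with algebraic flat bundles on $X$. Degrees and slopes are taken with respect to $L$.

The construction below is that of unit-root crystals \cite{Cre}; see \cite{DW} for its relation to semistable bundles. We verify the properties we need directly.

\begin{lemma}\label{functor}
There is a rank-preserving $\bar\Q_p$-linear tensor functor $D$, from $p$-adic representations of $\pi$ to flat bundles on $X$, such that:
\begin{enumerate}
\item $\Hom(DV,DW)=\Hom_\pi(V,W)\otimes_{\bar\Q_p}\C$;
\item the vector bundle underlying $DV$ is slope semistable of degree $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
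Choose a $\pi$-stable $\cO_E$-lattice $T$ in $V$, and replace $K$ by a finite extension containing $E$. Let $\mathcal Y_m\to\cX$ be a connected finite \'etale Galois cover trivialising $T/p^m$. On $\mathcal Y_m\otimes A/p^m$, the bundle $(T/p^m)\otimes_{\cO_E}\cO$ has the integrable connection $1\otimes\mathrm d$ relative to $A/p^m$. It descends to a bundle with connection $\cE_m$ on $\cX\otimes A/p^m$.

These are compatible as $m$ varies, so by Grothendieck's existence theorem they come from a bundle $\cE$ with integrable connection on $\cX$. Set $DV:=\cE\otimes_A\C$. The construction commutes with extending $E$ and $K$, and any two lattices are commensurable, so the choices do not matter. It respects tensor products and duals.

The scheme $\mathcal Y_m$ is smooth and proper over $A$, with connected special fibre. So the global functions on $\mathcal Y_m\otimes A/p^m$ are just $A/p^m$, and
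$$
\rH^0(\cE_m)=\bigl((T/p^m)\otimes_{\cO_E}A\bigr)^\pi,
$$
with all sections horizontal. Passing to the limit gives $\rH^0(\cX,\cE)=T^\pi\otimes_{\cO_E}A$. Applied to $V^\vee\otimes W$, this proves (1).

The bundle $\cE_k$ is trivialised by a finite \'etale cover, so is semistable of degree $0$. A subsheaf of $DV$ of positive degree would be defined over a finite extension of $K$. It would extend to a subsheaf of $\cE$ with quotient flat over the base, and so reduce to a subsheaf of $\cE_k$ of the same degree. This proves (2).
\end{proof}

\begin{lemma}\label{samegroup}
If $V$ and $DV$ are both semisimple, then $V\otimes\C$ and $DV$ have isomorphic monodromy groups as representations of $\Gamma$.
\end{lemma}
\begin{proof}
By Lemma \ref{functor}, $D$ induces a fully faithful $\C$-linear tensor functor from the Tannakian category generated by $V\otimes\C$ to that generated by $DV$. The latter is semisimple, so each of its objects is a direct summand of a sum of tensor products of copies of $DV$ and its dual. Idempotents lift by full faithfulness, so the functor is an equivalence. Since $\C$ is algebraically closed, the Tannakian groups are isomorphic \cite[\S3]{DM}.
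\end{proof}

\begin{lemma}\label{unitary}
Let $V$ be an irreducible flat bundle on $X$ with $\rH^1(X,\End V)=0$. If its underlying vector bundle is semistable, then $V$ is unitary.
\end{lemma}
\begin{proof}
As $V$ is rigid, it underlies a polarised complex variation of Hodge structure, by \cite[Lemma 4.5]{Sim}. As $V$ is irreducible, the associated Higgs bundle $\bigoplus_i F^i/F^{i+1}$ is stable of degree $0$, by \cite[\S\S1, 4]{Sim}.

Let $F^a$ be the smallest non-zero step of the Hodge filtration. If $F^a\ne V$, then $\bigoplus_{i<a}F^i/F^{i+1}$ is a non-zero proper Higgs subbundle, so has negative degree. Then $\deg F^a>0$, contradicting semistability of $V$. Thus there is only one Hodge type, and the polarisation is definite.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
The following are equivalent:
\begin{enumerate}
\item $\ker(\spec)$ has finite image in every continuous representation $\pi_1(\cX_{\bar K})\to\GL_n(\bar\Q_p)$;
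\item every representation $\Gamma\to\GL_n(\C)$ has finite image.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\Gamma$ is dense in $\hat\Gamma$ and $\bar\Q_p\subset\C$, (2) implies (1). Assume (1). By Proposition \ref{vanish}, all the conclusions of Proposition \ref{oneprime} hold.

Let $\Sigma_n$ be the set of isomorphism classes of $n$-dimensional complex representations of $\Gamma$ whose monodromy group has no non-trivial finite normal subgroup. This set is finite, and is stable under $\mathrm{Aut}(\C)$. We first show that it contains only the trivial representation.

Each $V\in\Sigma_n$ is defined over $\bar\Z\subset\bar\Z_p$, so is the complexification of a $p$-adic representation. The image of $N$ in that representation is a finite subgroup of the monodromy group. It is normalised by $\Gamma$, hence by the whole monodromy group, so it is trivial. Therefore $V$ comes from a $p$-adic representation of $\pi$, and we may apply $D$.

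All representations of $\Gamma$ are semisimple, so $DV\in\Sigma_n$ by Lemma \ref{samegroup}. By Lemma \ref{functor}(1), the resulting map
$$
D\colon\Sigma_n\to\Sigma_n
$$
is injective. As $\Sigma_n$ is finite, it is also surjective. Consequently the flat bundle of \emph{every} $V\in\Sigma_n$ is semistable of degree $0$ as a vector bundle. The same then holds for its irreducible flat summands, which are unitary by Lemma \ref{unitary}.

Now realise $V\in\Sigma_n$ over the ring of integers $\cO_F$ of a number field. All conjugates of $V$ lie in $\Sigma_n$, so all are unitary. The image of $\Gamma$ is then a bounded subset of the lattice $M_n(\cO_F)\subset M_n(F\otimes\R)$, so is finite. By the definition of $\Sigma_n$, it is trivial.

Finally, take any complex representation of $\Gamma$. Its monodromy group $G$ is reductive. The preimage $\Gamma'\subset\Gamma$ of $G^\circ$ has finite index, and $\rH^1(\Gamma',\C)=\rH^1(\Gamma,\C[\Gamma/\Gamma'])=0$. So $G^\circ$ has no non-trivial characters, and $\mathfrak g:=\mathrm{Lie}(G)$ is semisimple.

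The image of $G$ in $\mathrm{Aut}(\mathfrak g)$ contains the connected group of inner automorphisms, which must centralise any finite normal subgroup. An automorphism of $\mathfrak g$ commuting with all inner automorphisms is the identity. Hence the adjoint representation $\mathfrak g$ lies in $\Sigma_{\dim\mathfrak g}$, and is trivial. Since $\mathfrak g$ is semisimple, this forces $\mathfrak g=0$, so $G$ is finite.
\end{proof}

\begin{corollary}\label{never}
If $\Gamma$ has a complex representation with infinite image, then $\ker(\spec)$ surjects onto an infinite $p$-adic Lie group. In particular, $\spec$ is not injective, and the profinite groups $\pi_1(\cX_{\bar K})$ and $\pi_1(\cX_k)$ are not isomorphic.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{main}. For the last, an isomorphism would turn $\spec$ into a surjective endomorphism of a topologically finitely generated profinite group, and such an endomorphism is injective.
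\end{proof}

\begin{remark}
Theorem \ref{main} does not decide whether $\spec$ is injective when all representations of $\Gamma$ have finite image. Both behaviours then occur: consider a simply connected $X$, and a lifting of a simply connected Enriques surface in characteristic $2$. Our method says nothing about an infinite group $\hat\Gamma$ with no infinite linear quotient in characteristic $0$.
\end{remark}

\section{Varieties without a lifting}\label{nolift}

\subsection{Two Galois actions}

\begin{definition}
A finitely generated group $\Gamma$ is \emph{representation-rigid} if it has finitely many isomorphism classes of irreducible complex representations in each dimension.
\end{definition}

In that case $\Gamma^{\mathrm{ab}}$ is finite, and each irreducible representation is defined over a number field. Given an embedding $\iota\colon\bar\Q\to\bar\Q_l$, we say that a representation $V$ over $\bar\Q$ is \emph{integral at $\iota$} if $\iota V$ has bounded image, or equivalently is an $l$-adic representation.

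We will need companions for $p$-adic representations in characteristic $p$, with notation as in \S\ref{weights}.

\begin{theorem}[{\cite[Theorem 2.1]{Cre}, \cite[Theorem 4.2]{AE}}]\label{pcomp}
Let $q$ be a power of $p$, and $V$ an irreducible $p$-adic representation of $\pi_1(Y_0)$ with determinant of finite order. For any $l\ne p$ and any field isomorphism $\sigma\colon\bar\Q_p\to\bar\Q_l$, there is an irreducible $l$-adic representation, with determinant of finite order, whose Frobenius characteristic polynomials are the images under $\sigma$ of those of $V$.
\end{theorem}

Here the first reference turns $V$ into an irreducible unit-root convergent $F$-isocrystal. This is overconvergent because $Y_0$ is proper, so the second reference applies.

\begin{theorem}\label{rigid}
Let $Y$ be a smooth connected projective variety over $\bar\F_p$. Suppose that $\pi_1(Y)\cong\hat\Gamma$, with $\Gamma$ representation-rigid. Then:
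\begin{enumerate}
\item every irreducible representation of $\Gamma$ is integral at all finite places not above $p$;
\item every irreducible complex representation $V$ of $\Gamma$ satisfies $\bar V\cong V^\vee$;
\item if all irreducible representations of dimension $n$ are integral above $p$, then they all have finite image.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $n$. Let $\mathcal B$ be the finite set of irreducible $n$-dimensional representations of $\Gamma$ over $\bar\Q$, up to isomorphism. For each prime $l$, let $\mathcal R_l$ be the set of irreducible $n$-dimensional $l$-adic representations of $\pi_1(Y)$. An embedding $\iota\colon\bar\Q\to\bar\Q_l$ identifies $\mathcal R_l$ with the set of elements of $\mathcal B$ which are integral at $\iota$.

Choose a model $Y_0/\F_q$ with a rational point. Since $|\mathcal R_l|\le|\mathcal B|$, we may enlarge $q$ so that $\phi$ acts trivially on $\mathcal R_l$ for all $l$, including $p$. Lemma \ref{extend} then applies to every element of every $\mathcal R_l$.

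Consider families $P=(P_y)$ of polynomials over $\bar\Q$, indexed by the closed points of $Y_0$, with the following property: for some $l\neq p$ and some $\iota$, the family $\iota P$ comes from a geometrically irreducible $n$-dimensional $l$-adic representation of $\pi_1(Y_0)$ with determinant of finite order. By Theorem \ref{companions} and Lemma \ref{betti}, the property then holds for all $l\ne p$ and all $\iota$.

Let $\mathcal F$ be the set of such families modulo twisting by finite order characters of $\hat\Z$. The group $\Gal(\bar\Q/\Q)$ acts on $\mathcal F$ with open stabilisers. By Lemma \ref{extend} and Chebotarev's theorem, each $\iota\colon\bar\Q\to\bar\Q_l$ with $l\ne p$ gives maps
$$
\mathcal F\xrightarrow{\ \sim\ }\mathcal R_l\hookrightarrow\mathcal B. \eqno(*)
$$
These commute with duality, and with the action of $\Gal(\bar\Q_l/\Q_l)$ through $\iota$.

(1) As $\Gamma$ is finitely generated, all elements of $\mathcal B$ are integral at all places above $l$ once $l$ is large. So $|\mathcal F|=|\mathcal B|$, and $(*)$ is bijective for every $l\ne p$ and every $\iota$.

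(2) Let $c$ be complex conjugation. Frobenius eigenvalues have complex absolute value $1$, so $c$ acts on $\mathcal F$ as duality. Choose a finite Galois extension $E$ of $\Q$ through which the actions on $\mathcal F$ and $\mathcal B$ both factor. By Chebotarev's theorem, there are $l\neq p$, an embedding $\iota$, and an element of $\Gal(\bar\Q_l/\Q_l)$ which induces $c$ on $E$. The bijection $(*)$ for this $\iota$ commutes with both $c$ and duality. So $c$ acts as duality on $\mathcal B$.

(3) Fix $\iota\colon\bar\Q\to\bar\Q_p$. The hypothesis says that $|\mathcal R_p|=|\mathcal B|=|\mathcal F|$. Extend an element of $\mathcal R_p$ to $\pi_1(Y_0)$ by Lemma \ref{extend}, and apply Theorem \ref{pcomp}. The resulting $l$-adic representation stays irreducible over every finite extension of $\F_q$, by the same theorem and Chebotarev's theorem, so it is geometrically irreducible. Thus the Frobenius polynomials of our $p$-adic representation are $\iota P$, for a well-defined class $[P]\in\mathcal F$.

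This map $\mathcal R_p\to\mathcal F$ is injective by Chebotarev's theorem, so it is bijective. Eigenvalues in a $p$-adic representation are $p$-adic units. Therefore, for every $[P]\in\mathcal F$, the roots of each $P_y$ are units at $\iota$. As $\mathcal F$ is Galois stable, they are units at all places above $p$. By Theorem \ref{companions}(2) and Kronecker's theorem, they are roots of unity; compare \cite{Kos}.

These roots have degree at most $n$ over a fixed number field, so their orders are bounded. Frobenius elements are dense, so the character of the corresponding $l$-adic representation takes finitely many values. An absolutely irreducible linear group with finitely many traces is finite, by Burnside's theorem. So all elements of $\mathcal R_l$, and hence of $\mathcal B$, have finite image.
\end{proof}

\subsection{Arithmetic lattices}

Let $G$ be a simply connected, absolutely almost simple group over a number field $F$. Let $S$ be a finite set of places containing the infinite ones, such that $G$ is isotropic at each finite place in $S$ and
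$$
\sum_{v\in S}\mathrm{rank}_{F_v}G\ge2.
$$
Let $\Gamma\subset G(F)$ be an $S$-arithmetic subgroup. It is finitely generated, and Zariski dense in $\mathrm{Res}_{F/\Q}G$. By Margulis' superrigidity theorem \cite[Theorem VIII.B]{Mar}, every complex representation of $\Gamma$ agrees on a subgroup of finite index with an algebraic representation of $\mathrm{Res}_{F/\Q}G$.

A real semisimple group is \emph{of Hodge type} if it is an inner form of its compact form. Equivalently, $\bar W\cong W^\vee$ for all its irreducible complex algebraic representations $W$.

\begin{corollary}\label{lattices}
If $\hat\Gamma$ is the \'etale fundamental group of a smooth projective variety over $\bar\F_p$, then:
\begin{enumerate}
\item $F$ is totally real, and $G$ is of Hodge type at every real place;
\item every finite place in $S$ lies above $p$;
\item $S$ contains a finite place.
\end{enumerate}
\end{corollary}
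\begin{proof}
By superrigidity, all complex representations of $\Gamma$ are semisimple. So the moduli schemes of irreducible representations over $\C$ have zero tangent spaces, and $\Gamma$ is representation-rigid.

(1) Take $\sigma\colon F\to\C$ and a non-trivial irreducible algebraic representation $W$ of $G_\sigma$. By Theorem \ref{rigid}(2) and Zariski density, $\bar W\cong W^\vee$ as representations of $\prod_\tau G_\tau$. The two sides factor through $G_{\bar\sigma}$ and $G_\sigma$ respectively. So $\sigma$ is real, and $G$ is of Hodge type there.

(2) Let $v\in S$ be finite. Since $\Gamma$ is a lattice in $\prod_{w\in S}G(F_w)$ and $G(F_v)$ is non-compact, $\Gamma$ is unbounded in $G(F_v)$. The adjoint representation is therefore not integral at $v$, and $v\mid p$ by Theorem \ref{rigid}(1).

(3) If $S$ has no finite place, then $\Gamma$ preserves a lattice in every rational representation of $\mathrm{Res}_{F/\Q}G$. By superrigidity, every irreducible representation of $\Gamma$ is then integral at every finite place. Theorem \ref{rigid}(3) would make the adjoint representation finite, contradicting Zariski density.
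\end{proof}

\begin{example}
For $n\ge3$ and $m\ge1$, no finite index subgroup of $\SL_n(\Z[1/m])$ has profinite completion isomorphic to the fundamental group of a smooth projective variety over any $\bar\F_p$. Indeed, $\SL_n(\R)$ is not of Hodge type. For $m=1$, the corresponding statement about K\"ahler groups is due to Simpson \cite[\S4]{Sim}.
\end{example}

\begin{example}
Let $\Gamma\subset\Sp_{2g}(\Z)$ be torsion-free of finite index, with $g\ge3$. The boundary of the Satake compactification of the associated Siegel variety has codimension $g$. A general surface section therefore avoids the boundary, and by the Lefschetz theorem it is a smooth projective surface with fundamental group $\Gamma$.

Corollary \ref{never} shows that $\hat\Gamma$ does not survive any good reduction of this surface. Corollary \ref{lattices}(3) shows more: $\hat\Gamma$ is not the fundamental group of any smooth projective variety over any $\bar\F_p$.
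\end{example}

\end{document}
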